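\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Mbar}{\overline M}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Xcal}{\mathcal X}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ine}{Ine}
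\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\id}{id}

\title[Automorphism groups of high models]{Automorphism groups of
sufficiently high birational models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth complex projective rational surface has a
blowup whose automorphism group is discrete, is not finitely generated,
and contains elements of positive entropy. Every other projective variety
of dimension at least two has a smooth model all of whose further blowups
have finite automorphism group. In fact, for $n\ge3$, every projective
$n$-fold that maps onto $\Mbar_{0,n+3}$ has finite automorphism group.
The first result is proved by placing an arbitrary rational surface over
one point of a Coble surface. The second rests on a rigidity theorem for
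fibrations over surfaces that contain a negative curve.
\end{abstract}
\maketitle

\section{Introduction}

All varieties are irreducible and defined over $\CC$. A \emph{model} of
a variety $V$ is a smooth projective variety birational to $V$. A model
$X$ \emph{dominates} a model $Y$ if there is a birational morphism
$X\to Y$.

Dinh, Oguiso, Yu and Zhou \cite{DOYZ} have found a rational surface whose
automorphism group is discrete and not finitely generated. Like the
earlier examples, it is a carefully chosen blowup of a special variety,
and one would expect enough additional blowups to destroy its
automorphisms for good. We determine, in every dimension, when this
expectation is correct. It fails for rational surfaces and for no other
variety of dimension at least two.

\begin{theorem}\label{thm:main}
Let $V$ be a projective variety of dimension at least $2$.
\begin{enumerate}
\item If $V$ is a rational surface, then every model of $V$ is dominated
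by a model $X$ such that $\Aut(X)$ is discrete, is not finitely
generated, and contains an element of positive entropy.
\item If $V$ is not a rational surface, then $V$ has a model $Y$ such
that $\Aut(X)$ is finite for every model $X$ dominating $Y$.
\end{enumerate}
\end{theorem}

In particular, a variety of dimension at least two is a rational surface
if and only if each of its models is dominated by a model with infinite
automorphism group. Part (i) applies, for instance, to the blowup of
$\PP^2$ at any number $r\ge9$ of very general points, which itself has no
nontrivial automorphism \cite{Hi}.

Both parts have more precise forms.

\begin{theorem}\label{thm:surface}
Let $k\subset\CC$ be a countable algebraically closed field and let $Y$
be a smooth projective rational surface defined over $k$. There are a
model $Z$ dominating $Y$ and a smooth rational curve $C\subset Z$, both
defined over $k$, with the following properties.
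\begin{enumerate}
\item Some automorphism of $Z$ of positive entropy fixes $C$ pointwise.
\item For every $q\in C(\CC)\setminus C(k)$, the group $\Aut(\Bl_qZ)$ is
discrete and not finitely generated.
\end{enumerate}
\end{theorem}

Let $\Mbar_{0,n+3}$ be the moduli space of stable rational curves with
$n+3$ marked points. It is a smooth projective rational variety of
dimension $n$.

\begin{theorem}\label{thm:higher}
Let $X$ be a projective variety of dimension $n\ge3$. If there is a
surjective morphism $X\to\Mbar_{0,n+3}$, then $\Aut(X)$ is finite.
\end{theorem}

By Theorem~\ref{thm:surface}, the same statement is false for $n=2$.

We follow the notation of \cite{DOYZ}. For a curve $C$ on a surface $Z$,
the group $\Aut(Z,C)$ consists of the automorphisms preserving $C$, and
the inertia group $\Ine(Z,C)$ consists of those fixing $C$ pointwise.

\medskip
\noindent\textbf{Outline of the proof.}
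In Section~\ref{sec:prelim} we construct a rational surface $T$ with two
disjoint rational curves $C$ and $R$, and a group
$\Gamma\subset\Aut(T)$. This group fixes $R$ pointwise and acts on $C$
with Zariski dense image and nontrivial kernel.

In Section~\ref{sec:inertia}, a Jonqui\`eres transformation shows that
any given rational surface is dominated by a surface $Z$ obtained from
$T$ by blowups over a single point $p\in R$. The action of $\Gamma$ on
jets at $p$ is solvable, while its action on $C$ is not. So a large
subgroup of $\Gamma$ lifts to $Z$, however many blowups are needed. We
deduce that $\Ine(Z,C)$ is not finitely generated.
Section~\ref{sec:family} transfers this property to the full automorphism
group of one more blowup.

Section~\ref{sec:fibration} is independent of the preceding ones. There
we study a morphism from $X$ onto a surface $B$, with $\dim X\ge3$. We
differentiate the relations $\xi^2\equiv0$, for isotropic classes $\xi$
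on $B$, along the Lie group that preserves the intersection form of $X$.
The Hodge index theorem turns the result into an inequality for each
curve on $B$. If $B$ has Picard number at least three and contains a
negative curve, these inequalities force a subgroup of finite index of
$\Aut(X)$ to preserve the fibration. In Section~\ref{sec:proof} we apply
this to the forgetful maps onto $\Mbar_{0,5}$ and finish all the proofs.

\medskip
\noindent\textbf{Brief history and current status.}
Mazur \cite[\S17]{Ma} asked whether $\Aut(X)/\Aut^0(X)$ is finitely
generated for every smooth projective variety $X$. Counterexamples were
given by Lesieutre \cite{Le} in dimension six and by Dinh and Oguiso
\cite{DO} in dimension two. A surface that is a counterexample is
rational or is a blowup of a K3 or Enriques surface \cite{DGLOWY}. The
rational case was settled in \cite{DOYZ}, which is the closest work to
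Theorem~\ref{thm:surface}. Two ideas used below come from that paper: the
leading jet along a fixed curve, and the complete family of blowups. In
particular, Section~\ref{sec:family} is the argument of
\cite[Sections~4 and~5]{DOYZ}, repeated for our surfaces. Large groups of
rational surface automorphisms fixing a curve appear earlier in work of
Blanc \cite{Bla}.

Restrictions on automorphisms of blowups in higher dimension were
obtained by Bayraktar and Cantat \cite{BC}, Truong \cite{Tr} and
Lesieutre \cite{Le2}. Those results impose conditions on the centers, or
conclude that an automorphism is imprimitive. In
Theorem~\ref{thm:higher} there is no condition on the morphism. The group
$\Aut(\Mbar_{0,n+3})$ itself was computed by Bruno and Mella \cite{BM}.
The use of Hodge index inequalities and of algebraic groups acting on
cohomology goes back to Dinh and Sibony \cite{DS} and to Cantat and
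Zeghib \cite{CZ}.

Theorem~\ref{thm:main} answers Mazur's question for all sufficiently high
models in every birational class of dimension at least two. It does not
address minimal models, for which the question is tied to the
Morrison--Kawamata cone conjecture; see \cite{Se} for a recent account
of that conjecture.

\medskip
\noindent\textbf{Relation to the real form problem.}
A variety with finite automorphism group has finitely many real forms.
Hence Theorem~\ref{thm:main}(ii) also gives finiteness of real forms for
all sufficiently high models, except for rational surfaces. Rational
surfaces with infinitely many real forms exist \cite{DOY}, but our method
does not settle the following.

\begin{question}
Is every smooth projective rational surface dominated by one with
infinitely many real forms?
\end{question}

\section{Preliminaries}\label{sec:prelim}

In this section we construct the surface $T$ and the group $\Gamma$. We
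start from a K3 surface of tridegree $(2,2,2)$ and its three classical
involutions.

Let $x,y,z$ be affine coordinates on $(\PP^1)^3$, and let $W$ be the
surface of tridegree $(2,2,2)$ given by
\begin{equation}\label{eq:W}
\begin{aligned}
 &a_1(x-yz)^2+a_2(y-zx)^2+a_3(z-xy)^2\\
 &\qquad+b_1x(y-z)^2+b_2y(z-x)^2+b_3z(x-y)^2=0.
\end{aligned}
\end{equation}
It is preserved by $\theta(x,y,z)=(1/x,1/y,1/z)$ and is singular at
\[
 O=(0,0,0),\qquad O'=(\infty,\infty,\infty),\qquad P=(1,1,1).
\]
The quadratic part of \eqref{eq:W} at $O$ is $a_1x^2+a_2y^2+a_3z^2$. In
the coordinates $(u_1,u_2,u_3)=(x-1,y-1,z-1)$, the quadratic part at $P$
is $\sum q_{ij}u_iu_j$, where
\[
 q_{ii}=a+b_j+b_l,\qquad q_{jl}=2a_i-a-b_i,\qquad a:=a_1+a_2+a_3,
\]
for $\{i,j,l\}=\{1,2,3\}$. If all $q_{ij}$ vanish, then $b_i=-a/2$ and
$a_i=a/4$ for all $i$, so all the parameters vanish. Thus the six numbers
$q_{ij}$ are linear coordinates on the parameter space. Put
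$c_{ij}:=q_{ij}^2/(q_{ii}q_{jj})$.

\begin{lemma}\label{lem:parameters}
The parameters can be chosen in $\Qbar$ so that the following hold.
\begin{enumerate}
\item The points $O,O',P$ are ordinary double points of $W$ and are its
only singular points. The only fixed point of $\theta$ on $W$ is $P$.
\item All $a_i$ and $q_{ii}$ are nonzero, and the curve $W\cap\{x=0\}$ is
irreducible and reduced.
\item We have $c_{12}=\cos^2(\pi/m)$ for some integer $m\ge3$, and
neither $4c_{13}$ nor $4c_{23}$ is an algebraic integer.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find the base points of the linear system \eqref{eq:W}. At a
base point, the homogenized equations $x=yz$, $y=zx$, $z=xy$ hold. They
show that if one coordinate is $\infty$ then all are, and that otherwise,
if one coordinate is $0$, then all are. In the remaining case the last
three terms of \eqref{eq:W} give $x=y=z$, and hence $x=1$. So the base
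points are $O,O',P$. By Bertini's theorem and the formulas for the
quadratic parts, (i) holds for general parameters.

In the coordinates $s=1/y$ and $t=1/z$, the curve $W\cap\{x=0\}$ has the
equation $a_1+a_2t^2+a_3s^2+b_2s+b_3t=0$. So (ii) also holds for general
parameters. Finally, the map from the parameter space given by
$(q_{11},q_{22},q_{33},c_{12},c_{13},c_{23})$ is dominant, and (iii)
allows infinitely many algebraic values for each of these six functions.
Hence (iii) can be met in any nonempty Zariski open set of parameters.
\end{proof}

Fix such parameters. The minimal resolution $S$ of $W$ is a K3 surface.
The involution $\theta$ lifts to $S$. It exchanges the exceptional curves
over $O$ and $O'$. Its differential at $P$ is $-\id$, so its fixed locus
on $S$ is the exceptional conic over $P$. Therefore
\[
 T:=S/\langle\theta\rangle
\]
is smooth. Let $C\subset T$ be the branch curve, and let $R\subset T$ be
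the image of the exceptional curve over $O$. These are disjoint smooth
rational curves, with $C^2=-4$ and $R^2=-2$.

Let $\omega$ be a nonzero holomorphic $2$-form on $S$. Then
$\theta^*\omega=-\omega$, and $\omega^{\otimes2}$ descends to a nowhere
vanishing section
\[
 \eta\in H^0(T,2K_T+C).
\]
So $2K_T\sim-C$. As $H^1(T,\Ocal_T)=0$, Castelnuovo's criterion shows
that $T$ is rational.

Thus $T$ is a Coble surface with irreducible boundary. Coble expected the
inertia group of a general such surface to be trivial; see \cite{Pi}. The
condition on $c_{12}$ is there to make it nontrivial for $T$.

\begin{lemma}\label{lem:group}
There is a subgroup $\Gamma\subset\Aut(T,C)$ such that:
\begin{enumerate}
\item $\Gamma$ preserves $\eta$ and fixes $R$ pointwise;
\item the image of $\Gamma$ in $\Aut(C)=\PGL_2(\CC)$ is Zariski dense,
and it contains an element conjugate to $t\mapsto\lambda t$, where
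$\lambda$ is not an algebraic integer;
\item $\Gamma$ contains an element $h\ne\id$ that fixes $C$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the covering involution of the degree two map
$W\to(\PP^1)^2$ that forgets the $i$-th coordinate. It is an automorphism
of the minimal surface $S$. It commutes with $\theta$ and satisfies
$\sigma_i^*\omega=\pm\omega$. So it descends to $T$ and preserves $\eta$.

Take affine coordinates $v_1,v_2,v_3$ centered at $O$ or at $P$, and
write \eqref{eq:W} as $\alpha v_i^2+\beta v_i+\gamma=0$. By
Lemma~\ref{lem:parameters}(ii), $\alpha$ does not vanish at the center.
Hence $\sigma_i$, which is given by $v_i\mapsto-v_i-\beta/\alpha$, is
regular there and fixes the center. Its differential is the reflection in
the $i$-th coordinate vector $e_i$, orthogonal for the quadratic part of
the equation.

At $O$ these reflections are sign changes, and they generate
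$(\ZZ/2)^3$. Let $\Gamma$ be the image in $\Aut(T)$ of the group of
elements of $\langle\sigma_1,\sigma_2,\sigma_3\rangle$ with trivial
differential at $O$. Then (i) holds, and $\Gamma$ contains the images of
all $(\sigma_i\sigma_j)^2$.

At $P$, the differential of $\sigma_i\sigma_j$ has eigenvalues
$1,\lambda_{ij},\lambda_{ij}^{-1}$, where
\[
 \lambda_{ij}+\lambda_{ij}^{-1}=4c_{ij}-2 .
\]
On the conic $C$ it acts as $t\mapsto\lambda_{ij}t$ in a suitable
coordinate. Its fixed points are the two isotropic lines in the plane
$\langle e_i,e_j\rangle$. By Lemma~\ref{lem:parameters}(iii), one of
$\lambda_{13}^{\pm2}$ is not an algebraic integer, and likewise for
$\lambda_{23}^{\pm2}$. So $(\sigma_1\sigma_3)^2$ and
$(\sigma_2\sigma_3)^2$ have infinite order on $C$. They have no common
fixed point, because the two planes meet in the non-isotropic line
$\CC e_3$. Hence $\Gamma$ has no finite orbit on $C$. Every proper
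algebraic subgroup of $\PGL_2(\CC)$ has a finite orbit on $\PP^1$, so
(ii) follows.

The number $\lambda_{12}$ is a primitive $m$-th root of unity with
$m\ge3$. So $(\sigma_1\sigma_2)^2$ is not the identity, although its
differential at $O$ is trivial. By Cartan's lemma it has infinite order.
The image $h$ of $(\sigma_1\sigma_2)^{2m}$ satisfies (iii).
\end{proof}

\begin{lemma}\label{lem:plane}
There is a birational morphism $\mu:T\to\PP^2$, defined over $\Qbar$,
that does not contract $R$.
\end{lemma}

\begin{proof}
We work over $\Qbar$. The function $x+1/x$ defines a genus one fibration
$T\to\PP^1$. Its fiber over $\infty$ is isomorphic to the fiber of
$x:S\to\PP^1$ over $0$. By Lemma~\ref{lem:parameters}(ii), this fiber is
$R+R^*$, where $R^*$ is a $(-2)$-curve and $R\cdot R^*=2$.

Let $T\to T_0$ be the contraction to the relatively minimal model. It is
an isomorphism near $R+R^*$. The surface $T_0$ is a Halphen surface: the
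class $-K_{T_0}$ is a positive multiple of a fiber, and $T_0$ is a blowup
of $\PP^2$ at nine points, possibly infinitely near
\cite[Section~2]{CD}. By adjunction, each negative curve on $T_0$ is a
$(-1)$-curve or a $(-2)$-curve in a fiber. In particular,
\begin{equation}\label{eq:noneighbor}
 \text{no $(-2)$-curve on $T_0$ has intersection number $1$ with $R$.}
\end{equation}

Suppose that $T_0\to\PP^2$ contracts $R$ to a point $p_1$. Each
exceptional fiber is a chain of $(-2)$-curves followed by one
$(-1)$-curve. By \eqref{eq:noneighbor}, the fiber over $p_1$ has just two
components, and $R$ is the strict transform of the exceptional curve of
$p_1$. Among the other seven centers choose $p_2\in\PP^2$, and choose
$p_3$ either in $\PP^2$ or on the exceptional curve of $p_2$. A line
through $p_1,p_2,p_3$ would give a $(-2)$-curve violating
\eqref{eq:noneighbor}. So the conics through $p_1,p_2,p_3$ define a
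quadratic Cremona transformation. Its composite with $T_0\to\PP^2$ is a
birational morphism that maps $R$ onto a line.
\end{proof}

From now on we fix a point $p\in R(\Qbar)$ at which $\mu$ is a local
isomorphism. Then $\mu^{-1}(\mu(p))=\{p\}$ and $p\notin C$.

\section{The inertia group}\label{sec:inertia}

Let $k$ and $Y$ be as in Theorem~\ref{thm:surface}. We construct the
surface $Z$ and prove that $\Ine(Z,C)$ is not finitely generated
(Proposition~\ref{prop:inertia}).

\begin{lemma}\label{lem:Z}
There is a model $Z$ dominating $Y$, with a birational morphism
$\beta:Z\to T$, all defined over $k$, such that:
\begin{enumerate}
\item $\beta$ is an isomorphism over $T\setminus\{p\}$;
\item over every algebraically closed extension of $k$, the automorphism
group of $Z$, and of each blowup of $Z$ at a point, acts faithfully on
the Picard group.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $k$. After replacing $Y$ by a model dominating it, we have a
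birational morphism $\nu:Y\to\PP^2$ that factors through the blowup of
four points in general position. Let $\Sigma\subset\PP^2$ be the finite
set over which $\nu$ is not an isomorphism. Use coordinates $[r:s:t]$ on
$\PP^2$. After composing $\mu$ and $\nu$ with linear maps, we have
$\mu(p)=[0:1:0]$ and $\Sigma=\{[r_i:s_i:1]\mid1\le i\le d\}$. Put
\[
 F(r,t):=\prod_{i=1}^d(r-r_it),\qquad
 \psi[r:s:t]:=[\,rF:sF+t^{d+1}:tF\,].
\]
The map $\psi$ is birational, since on the chart $t=1$ it is
$(r,s)\mapsto(r,s+1/F(r,1))$.

Consider a point other than $[0:1:0]$. If $F\ne0$ there, then $\psi$ is
defined at the point and does not change $[r:t]$, so the image is not in
$\Sigma$. If $F=0$ there, then $t\ne0$, and $\psi$ sends the point to
$[0:1:0]\notin\Sigma$. Hence the birational map
\[
 \nu^{-1}\circ\psi\circ\mu:T\dashrightarrow Y
\]
is a morphism on $T\setminus\{p\}$. Resolving its indeterminacy gives $Z$
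and (i).

Let $X$ be $Z$ or a blowup of $Z$, and let $f\in\Aut(X)$ act trivially on
$\Pic(X)$. Then $f$ preserves the pullback of $\Ocal(1)$ under
$X\to Y\to\PP^2$, so it is induced by a linear map of $\PP^2$. It also
preserves each negative curve, so this linear map fixes the four points
in general position. Thus $f=\id$.
\end{proof}

We write $C$ also for its preimage in $Z$. It is again a $(-4)$-curve.

\begin{lemma}\label{lem:N}
Every element of $\Aut(Z,C)$ descends to $T$. Moreover, $\Aut(Z,C)$
contains a normal subgroup $N$ of $\Gamma$ whose image in $\Aut(C)$ is
Zariski dense.
\end{lemma}

\begin{proof}
Since $2K_T+C\sim0$ and $p\notin C$, the only effective divisor in
$|2K_Z+C|$ is $2K_{Z/T}$. Its support is the exceptional locus of
$\beta$. So $\Aut(Z,C)$ preserves this locus and descends to $T$.

The morphism $\beta$ is the blowup of an ideal that contains a power
$\mathfrak m_p^l$ of the maximal ideal at $p$. Let $N$ be the kernel of
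the action of $\Gamma$ on $\Ocal_{T,p}/\mathfrak m_p^l$. Then $N$
preserves this ideal, so it lifts to $Z$. The group $\Gamma$ preserves
the tangent line of $R$ at $p$. It therefore acts on
$\Ocal_{T,p}/\mathfrak m_p^l$ by triangular matrices in a suitable
monomial basis, and $\Gamma/N$ is solvable. So $N$ contains a term of the
derived series of $\Gamma$. As $\PGL_2(\CC)$ is perfect, the density
follows from Lemma~\ref{lem:group}(ii).
\end{proof}

Put
\[
 U:=\{f\in\Ine(T,C)\mid f^*\eta=\eta\}.
\]
This group is normalized by $\Gamma$. Every automorphism of $T$
multiplies $\eta$ by a constant, and hence lifts to the double cover $S$.
The group $\Aut(S)$ acts on $\CC\omega$ through a finite group
\cite[Theorem~14.10]{Ue}. So $U$ has finite index in $\Ine(T,C)$.

Let $\Ical$ be the ideal sheaf of $C$ in $T$. By adjunction, $\eta$
induces an isomorphism
\begin{equation}\label{eq:conormal}
 \Ical/\Ical^2\simeq T_C^{\otimes2},
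\end{equation}
which is equivariant under $\Gamma$ and $U$. Thus $U$ acts trivially on
each $\Ical^j/\Ical^{j+1}$. For $r\ge1$ define, using germs along $C$,
\[
 U_r:=\{f\in U\mid(f^*-1)\Ical^j\subset\Ical^{j+r}
        \text{ for all }j\ge0\}.
\]
Then $U_1=U$, $[U_r,U_s]\subset U_{r+s}$ and $\bigcap_rU_r=\{\id\}$. In
particular each $U/U_r$ is nilpotent.

For $d\ge1$ let $V_d:=H^0(C,T_C^{\otimes d})$. This is an irreducible
representation of $\PGL_2(\CC)$ of dimension $2d+1$. The element
$t\mapsto\lambda t$ acts on it with the eigenvalues $\lambda^j$,
$|j|\le d$.

\begin{lemma}\label{lem:jet}
Let $M\ne\{\id\}$ be a subgroup of $U$ normalized by a subgroup
$\Gamma'\subset\Gamma$. Then there are $r,d\ge1$ and a nonzero
$\Gamma'$-equivariant homomorphism $J:M\to V_d$ that vanishes on
$M\cap U_{r+1}$.
\end{lemma}

\begin{proof}
Let $r$ be the largest integer with $M\subset U_r$. For $f\in U_r$ put
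$\delta_f:=f^*-1$. We have
\[
 \delta_f(ab)=a\,\delta_fb+b\,\delta_fa+\delta_fa\,\delta_fb,\qquad
 \delta_{gf}=\delta_f+\delta_g+\delta_f\delta_g .
\]
So $\delta_f$ induces a derivation $\Ocal_C\to\Ical^r/\Ical^{r+1}$, which
is additive in $f$. By \eqref{eq:conormal}, this derivation is an element
of $V_{2r+1}$. If it is nonzero for some $f\in M$, we take it as $J(f)$.

Otherwise $\delta_f\Ocal_T\subset\Ical^{r+1}$ for all $f\in M$. Then
$\delta_f$ induces an $\Ocal_C$-linear map
$\Ical/\Ical^2\to\Ical^{r+1}/\Ical^{r+2}$, again additive in $f$. This
map is an element of $V_{2r}$, and we take it as $J(f)$. If $J(f)=0$,
then $f\in U_{r+1}$. So $J\ne0$ by the choice of $r$.

Both constructions are canonical, hence equivariant, and both vanish on
$U_{r+1}$.
\end{proof}

\begin{proposition}\label{prop:inertia}
The group $\Ine(Z,C)$ is not finitely generated.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:N}, we may regard $\Ine(Z,C)$ as a subgroup of
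$\Ine(T,C)$. It contains $M:=N\cap U$, and $M$ is normalized by all of
$\Gamma$.

We first show that $M\ne\{\id\}$. Let $h\in\Gamma\cap U$ be as in
Lemma~\ref{lem:group}(iii). The commutators $[g,h]$ with $g\in N$ lie in
$M$. If they were all trivial, then Lemma~\ref{lem:jet}, applied to
$\langle h\rangle$ and $N$, would give a nonzero $N$-invariant vector in
some $V_d$. This is impossible because the image of $N$ is Zariski dense.

Now apply Lemma~\ref{lem:jet} to $M$ and $\Gamma$, and suppose that
$\Ine(Z,C)$ is finitely generated. Then so is its finite index subgroup
$I:=\Ine(Z,C)\cap U$. The group $I/(I\cap U_{r+1})$ is finitely generated
and nilpotent, so its subgroup $M/(M\cap U_{r+1})$ is finitely generated.
Hence $J(M)$ is a nonzero, finitely generated, $\Gamma$-stable subgroup
of $V_d$. By irreducibility it spans $V_d$ over $\CC$.

Each element of $\Gamma$ satisfies a monic integral polynomial on $J(M)$,
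and therefore on $V_d$. So all its eigenvalues on $V_d$ are algebraic
integers. This contradicts Lemma~\ref{lem:group}(ii).
\end{proof}

\section{The complete family}\label{sec:family}

We now apply the method of \cite[Sections~4 and~5]{DOYZ} to the pair
$(Z,C)$. Let $\Delta\subset C\times Z$ be the graph of the inclusion of
$C$, and put
\[
 \Xcal:=\Bl_\Delta(C\times Z)\longrightarrow C .
\]
The fiber over $q$ is $\Bl_qZ$. Let $\Ecal$ be the exceptional divisor
and $\Fcal$ the class of a fiber.

\begin{lemma}\label{lem:relative}
The group of automorphisms of $\Xcal$ over $C$ is isomorphic to
$\Ine(Z,C)$.
\end{lemma}

\begin{proof}
The normal bundle of $\Delta$ is $T_Z|_C$, which has degree $C^2+2=-2$.
For a class $L$ pulled back from $Z$ we therefore have
\[
 L^2\Fcal=(L^2)_Z,\qquad L\Ecal^2=-L\cdot C,\qquad
 \Fcal\Ecal^2=-1,\qquad \Ecal^3=2,
\]
and all other cubic monomials in $L,\Ecal,\Fcal$ vanish.

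Let $g$ be an automorphism over $C$ and put $D:=g(\Ecal)$. Then
$D^2\Fcal=-1$ and $D^3=2$. Suppose that $D\ne\Ecal$. Then $D$ is the
strict transform of a prime divisor $D_0\subset C\times Z$, and
\[
 D\sim L+b\Fcal-e\Ecal\qquad\text{with } e\ge0 .
\]
Intersecting $D_0$ with a general curve $C\times\{z\}$ gives $b\ge0$. If
$D_0$ were $C\times C$, we would have $D^2\Fcal=-5$. So $D_0$ does not
contain a general curve $\{q\}\times C$, and $L\cdot C\ge0$. Since
$(L^2)_Z-e^2=D^2\Fcal=-1$, we get
\[
 D^3=-3b-3e^2(L\cdot C)-2e^3\le0,
\]
a contradiction.

So $g$ preserves $\Ecal$, and it descends to an automorphism of
$C\times Z$ over $C$ that fixes $\Delta$ pointwise. The resulting family
of automorphisms of $Z$ has constant action on $\Pic(Z)$. By
Lemma~\ref{lem:Z}(ii) the family is constant, so $g$ comes from
$\Ine(Z,C)$. Conversely, each element of $\Ine(Z,C)$ lifts to $\Xcal$.
\end{proof}

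\begin{proposition}\label{prop:generic}
The automorphism group $G$ of the geometric generic fiber of
$\Xcal\to C$ is not finitely generated.
\end{proposition}

\begin{proof}
The absolute Galois group of $\CC(C)$ acts trivially on the Picard group
of the geometric generic fiber. By Lemma~\ref{lem:Z}(ii), it acts
trivially on $G$. So each $g\in G$ is defined over $\CC(C)$. Let
$\Sigma(g)\subset C$ be the smallest finite set over whose complement $g$
extends to an automorphism of the family.

If $G$ is finitely generated, then
$\Sigma(G):=\bigcup_{g\in G}\Sigma(g)$ is the union of the sets
$\Sigma(g)$ for the generators, so it is finite. Each $f\in N$ acts
diagonally on $C\times Z$ and lifts to an automorphism $\tilde f$ of
$\Xcal$. This lift normalizes $G$, and
$\Sigma(\tilde fg\tilde f^{-1})=f(\Sigma(g))$. Thus $\Sigma(G)$ is
$N$-invariant. By Lemma~\ref{lem:N} it is empty.
Lemma~\ref{lem:relative} then gives $G\simeq\Ine(Z,C)$, contrary to
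Proposition~\ref{prop:inertia}.
\end{proof}

\section{Fibrations over surfaces}\label{sec:fibration}

In this section we prove the rigidity statement behind
Theorem~\ref{thm:higher}.

\begin{theorem}\label{thm:fibration}
Let $\varphi:X\to B$ be a surjective morphism from a smooth projective
variety of dimension $n\ge3$ to a smooth projective surface. Assume that
$B$ has Picard number at least $3$ and contains an irreducible curve of
negative self-intersection. Then a subgroup of finite index of $\Aut(X)$
preserves the algebraic closure of $\CC(B)$ in $\CC(X)$.
\end{theorem}

Let $N^1(X)$ be the space of real divisor classes modulo numerical
equivalence. We identify $N^1(B)$ with its pullback to $X$, and we write
$\langle\ ,\ \rangle$ for the intersection form of $B$. For two quadratic
expressions in classes of $N^1(X)$, the symbol $\equiv$ means that they
have the same product with any $n-2$ classes of $N^1(X)$.

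Fix a very ample class $A$ on $X$ and a very ample class $H$ on $B$. Let
$\Phi$ be the class of a general fiber of $\varphi$. Then
$\alpha\alpha'\equiv\langle\alpha,\alpha'\rangle\Phi$ for
$\alpha,\alpha'\in N^1(B)$. Put
\[
 \Qcal:=\{\xi\in N^1(B)\mid\langle\xi,\xi\rangle=0,\
          \langle\xi,H\rangle>0\}.
\]
This is the cone over a round sphere of dimension $\rho(B)-2\ge1$. Hence
\begin{equation}\label{eq:span}
 \text{every nonempty open subset of $\Qcal$ spans $N^1(B)$.}
\end{equation}

Let $\mathbf G\subset\GL(N^1(X))$ be the real algebraic group preserving
the $n$-linear intersection form of $X$. Fix an element $u$ of its Lie
algebra. For $\xi\in\Qcal$ we have $\xi^2\equiv0$, and so
$(e^{tu}\xi)^2\equiv0$ for all $t\in\RR$. The coefficients of $t$ and
$t^2$ give
\begin{equation}\label{eq:derivatives}
 \xi\cdot u\xi\equiv0,\qquad
 (u\xi)^2\equiv-\xi\cdot u^2\xi\qquad(\xi\in\Qcal).
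\end{equation}

For a prime divisor $D\subset X$, consider the symmetric bilinear form
\[
 q_D(\alpha,\alpha'):=D\cdot\alpha\cdot\alpha'\cdot A^{n-3}
\]
on $N^1(X)$. It is negative semidefinite on the orthogonal complement of
$A$. This is the Hodge index theorem on a resolution of the surface cut
out on $D$ by $n-3$ general members of $|A|$.

\begin{lemma}\label{lem:negative}
Let $D\subset X$ be a prime divisor with $\varphi(D)\ne B$, and let
$\xi\in\Qcal$. Then
\[
 q_D(H,u\xi)=0\qquad\text{and}\qquad q_D(u\xi,u\xi)\le0 .
\]
\end{lemma}

\begin{proof}
If $\varphi(D)$ is a point, then $N^1(B)$ lies in the kernel of $q_D$.
This gives the first assertion. By \eqref{eq:derivatives} we also get
$q_D(u\xi,u\xi)=-q_D(\xi,u^2\xi)=0$.

Suppose that $\varphi(D)$ is a curve $\gamma$. Let $D_s$ be the fiber of
$D\to\gamma$ over a general point. For $\alpha'\in N^1(X)$ put
$\tau(\alpha'):=D_s\cdot\alpha'\cdot A^{n-3}$. Then
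\begin{equation}\label{eq:fiberdegree}
 q_D(\alpha,\alpha')=\langle\alpha,\gamma\rangle\,\tau(\alpha')
 \qquad(\alpha\in N^1(B),\ \alpha'\in N^1(X)).
\end{equation}
By \eqref{eq:derivatives}, we have
$\langle\zeta,\gamma\rangle\,\tau(u\zeta)=0$ for all $\zeta\in\Qcal$. The
condition $\langle\zeta,\gamma\rangle\ne0$ defines a nonempty open subset
of $\Qcal$. By \eqref{eq:span}, the linear form $\tau\circ u$ vanishes on
$N^1(B)$. Hence $q_D(H,u\xi)=0$.

Formula \eqref{eq:fiberdegree} also gives $q_D(H,H)=0$ and $q_D(H,A)>0$.
Choose $c\in\RR$ with $q_D(u\xi-cH,A)=0$. Then
\begin{equation}\label{eq:hodge}
 q_D(u\xi,u\xi)=q_D(u\xi-cH,\,u\xi-cH)\le0
\end{equation}
by the Hodge index theorem.
\end{proof}

The negative curve is used only in the next lemma.

\begin{lemma}\label{lem:vanishing}
The linear form $\ell(\alpha):=\Phi\cdot u^2\alpha\cdot A^{n-3}$ vanishes
on $N^1(B)$.
\end{lemma}

\begin{proof}
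Let $\gamma\subset B$ be an irreducible curve and let $\xi\in\Qcal$. By
\eqref{eq:derivatives}, and by Lemma~\ref{lem:negative} for the
components of the effective divisor $\varphi^*\gamma$,
\begin{equation}\label{eq:sign}
 \langle\gamma,\xi\rangle\,\ell(\xi)
 =\varphi^*\gamma\cdot\xi\cdot u^2\xi\cdot A^{n-3}
 =-\varphi^*\gamma\cdot(u\xi)^2\cdot A^{n-3}\ge0 .
\end{equation}
Taking $\gamma$ ample shows that $\ell\ge0$ on $\Qcal$.

Now take $\gamma$ with $\langle\gamma,\gamma\rangle<0$. The hyperplane
$\gamma^\perp$ meets the interior of the positive cone of $B$. So
$\langle\gamma,\xi\rangle<0$ on a nonempty open subset of $\Qcal$. On
this subset \eqref{eq:sign} gives $\ell\le0$, and hence $\ell=0$. We
conclude by \eqref{eq:span}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibration}]
Let $\gamma\in|H|$ be general. By Bertini's theorem,
$D:=\varphi^*\gamma$ is smooth and irreducible. Let $\xi\in\Qcal$. By
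\eqref{eq:sign} and Lemma~\ref{lem:vanishing}, equality holds in
\eqref{eq:hodge}. The equality case of the Hodge index theorem on $D$
shows that $(u\xi-cH)|_D$ is numerically trivial. In other words,
$H\cdot u\xi\equiv cH^2$. By \eqref{eq:span} and linearity,
\[
 H\cdot uH\equiv c'H^2\qquad\text{for some }c'\in\RR .
\]

This holds for every $u$ in the Lie algebra of $\mathbf G$. The group
$\mathbf G$ acts on the quotient of $\operatorname{Sym}^2N^1(X)$ by the
relation $\equiv$, and we have shown that its Lie algebra preserves the
line spanned by $H^2$. So its identity component $\mathbf G^0$ preserves
this line. A real algebraic group has finitely many connected components.
Hence the automorphisms $g$ with $g^*\in\mathbf G^0$ form a subgroup of
finite index of $\Aut(X)$.

For such a $g$ we have $H^2\equiv c''(g^*H)^2$ with $c''\in\RR$, and so
\[
 H^2\cdot g^*H\cdot A^{n-3}=c''(g^*H)^3\cdot A^{n-3}=0 .
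\]
Thus $g^*H$ has degree zero on each component of a general fiber of
$\varphi$, and $\varphi\circ g$ is constant on these components. This
means that $g^*\CC(B)$ is algebraic over $\CC(B)$. The same holds for
$g^{-1}$, and the theorem follows.
\end{proof}

\begin{remark}
Some hypothesis on $B$ is needed. For an elliptic curve $E$, no subgroup
of finite index of $\GL_3(\ZZ)$ preserves a projection $E^3\to E^2$.
Likewise, let $f$ be an automorphism of positive entropy of a surface $Z$
fibered over $\PP^1$. Then no nontrivial power of $f\times\id$ preserves
the fibration $Z\times\PP^1\to\PP^1\times\PP^1$.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Let $Z$ and $C$ be as in Section~\ref{sec:inertia}. The group $\Ine(Z,C)$
embeds in $\GL(\Pic(Z))$. Suppose that all its elements have spectral
radius $1$. Their eigenvalues are then roots of unity by Kronecker's
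theorem, so the elements congruent to the identity modulo $3$ are
unipotent. By Kolchin's theorem, this subgroup of finite index is a group
of integral unitriangular matrices in a suitable basis. It is therefore
finitely generated, contrary to Proposition~\ref{prop:inertia}. So some
element has spectral radius greater than $1$. It has positive entropy by
Yomdin's theorem \cite{Yo}. This proves (i).

For (ii), choose a coordinate $t$ on $C$ defined over $k$, and let
$q\in C(\CC)\setminus C(k)$. Since $k$ is countable, the algebraically
closed fields $\overline{\CC(t)}$ and $\CC$ have the same transcendence
degree over $k$. So there is an isomorphism between them that is the
identity on $k$ and sends $t$ to $t(q)$. The family $\Xcal\to C$ is
defined over $k$. Hence this isomorphism identifies its geometric generic
fiber with $\Bl_qZ$, and identifies their automorphism groups. By
Proposition~\ref{prop:generic}, $\Aut(\Bl_qZ)$ is not finitely generated.
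It is discrete by Lemma~\ref{lem:Z}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Automorphisms lift to a functorial resolution of singularities
\cite[Chapter~3]{Ko}, so we may assume that $X$ is smooth. Normalize the
marked points as $0,1,\infty,x_1,\dots,x_n$. The $x_i$ generate the
function field of $\Mbar_{0,n+3}$, so they form a transcendence basis of
$\CC(X)$. Let $K_i$ and $K_{ij}$ be the algebraic closures of $\CC(x_i)$
and $\CC(x_i,x_j)$ in $\CC(X)$.

For $i\ne j$, the pair $(x_i,x_j)$ defines a forgetful morphism onto
$\Mbar_{0,5}$. This surface is the blowup of $\PP^2$ at four points, so
Theorem~\ref{thm:fibration} applies. Hence a subgroup $G$ of finite index
of $\Aut(X)$ preserves every $K_{ij}$. For distinct $i,j,l$, algebraic
independence gives $K_{ij}\cap K_{il}=K_i$. Since $n\ge3$, the group $G$
preserves every $K_i$. So it acts on the curve $B_i$ in the Stein
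factorization
\[
 X\longrightarrow B_i\longrightarrow\Mbar_{0,4}=\PP^1
\]
of $x_i$, and it preserves the finite set $\Sigma_i\subset B_i$ of points
with reducible fiber.

The forgetful morphism $x_i:\Mbar_{0,n+3}\to\PP^1$ is flat. Its geometric
generic fiber is irreducible, and its fibers over $0,1,\infty$ are
reducible. So $\Mbar_{0,n+3}\times_{\PP^1}B_i$ is irreducible of
dimension $n$, and $X$ maps onto it. Each fiber of $X\to B_i$ therefore
maps onto the corresponding fiber in $\Mbar_{0,n+3}$. Thus $\Sigma_i$
contains all the points over $0,1,\infty$.

A group of automorphisms of a smooth projective curve that preserves a
finite set of at least three points is finite. So $G$ has finite image in
$\prod_i\Aut(B_i)$. The kernel fixes $x_1,\dots,x_n$. It is finite
because $\CC(X)$ is a finite extension of $\CC(x_1,\dots,x_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every smooth projective rational surface is defined over a countable
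algebraically closed subfield of $\CC$, and an automorphism of $Z$ that
fixes $C$ pointwise lifts to $\Bl_qZ$. So (i) follows from
Theorem~\ref{thm:surface}. For (ii) we distinguish three cases.

\smallskip
\emph{Case 1: $n=\dim V\ge3$.} A transcendence basis of $\CC(V)$ defines
a dominant rational map $V\dashrightarrow\Mbar_{0,n+3}$. Let $Y$ be a
model on which this map is a morphism. Theorem~\ref{thm:higher} applies
to every model dominating $Y$.

\smallskip
\emph{Case 2: $V$ is a surface that is not ruled.} Let $V_0$ be its
minimal model, and choose $p_1\in V_0$. The group $\Aut^0(V_0)$ is an
abelian variety, so it acts with finite stabilizers. Since $\Aut(V_0)$
has countably many components, the stabilizer of $p_1$ in $\Aut(V_0)$ is
countable. Choose $p_2\ne p_1$ that is fixed by no nontrivial element of
this stabilizer, and let $Y$ be the blowup of $V_0$ at $p_1$ and $p_2$.

If $X$ dominates $Y$, then $\Aut(X)$ descends to $V_0$. It permutes the
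finitely many points over which $X\to V_0$ is not an isomorphism. So a
subgroup of finite index fixes $p_1$ and $p_2$, and this subgroup is
trivial.

\smallskip
\emph{Case 3: $V$ is birational to $B\times\PP^1$, where $B$ is a smooth
projective curve of genus at least one.} Let $Y$ be the blowup of
$B\times\PP^1$ at three points with distinct second coordinates, and let
$X$ dominate $Y$. The group $\Aut(X)$ preserves the fibration $X\to B$
and its nonempty finite set of reducible fibers. So a subgroup of finite
index acts trivially on $B$ and preserves each component of each fiber.

An element of this subgroup descends to an automorphism of
$B\times\PP^1$ over $B$ that fixes the three points. Every morphism
$B\to\PGL_2(\CC)$ is constant, so this automorphism is the identity.
\end{proof}

\end{document}
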